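\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\rk}{rk}

\title{A dice game for the random assignment problem,\\ and Slither for the random edge cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the complete bipartite graph $K_{n,n}$ with independent exponential edge costs, the $n$ costs in the minimum perfect matching have exactly the same joint distribution as $n$ charges collected in a simple dice game. We prove this for every $n$, and extend it to rank one rates and matroid constraints on both sides. Among the consequences are the stronger conjecture of Buck, Chan and Robbins, a Gumbel law for the most expensive edge, the large deviation rates of the total cost, and the optimal rate in its central limit theorem. The same method gives the exact distribution of the minimum edge cover on every bipartite graph with exponential costs. This proves W\"astlund's conjecture relating edge covers to uniform spanning trees.
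\end{abstract}

\section{Introduction}\label{S:intro}

Give the edges of $K_{n,n}$ independent exponential costs of mean 1, call the vertices on the two sides \emph{rows} and \emph{columns}, and let $C_n$ be the cost of the cheapest perfect matching. Our main result is that the optimisation can be replaced by throwing a die:

\begin{Thm}\label{T:dice}
Keep throwing a fair die with faces $1,\dots,n$, and let $N_t$ be the number of different faces seen in the first $t$ throws. After throw $t$, charge the amount
\[ \frac{E_t}{nN_t} \]
to every face that has so far come up exactly once. Here $E_1,E_2,\dots$ are exponential of mean $1$, independent of each other and of the die. Then the total charges of the faces $1,\dots,n$ have the same joint distribution as the costs of the edges at rows $1,\dots,n$ in the minimum perfect matching.
\end{Thm}

Take $n=2$ as an example. The first face is charged $1/2$ on average before the second throw. Once both faces have appeared, a face that has come up only once pays an average of $1/4$ per throw for an average of two throws. This happens to the second face always, and to the first with probability $1/2$. The total is $1/2+1/2+1/4=5/4$, the known value of $\E(C_2)$. For $n=3$, conditioning on one throw at a time gives
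\[ \E\left(e^{tC_3}\right)=\frac{6\,(162-90t+16t^2-t^3)}{(4-t)(3-t)^5}, \]
which agrees with the computation in \cite{W-mgf}.

The question behind this paper comes from \cite{W-slither}, where Johan W\"astlund found a dice game for the independence number of a random tree. He was led there by conjectures, of a kind going back to \cite{BCR}, that describe optimal solutions under exponential costs by coupon collector processes. In particular he conjectured the following statement. An \emph{edge cover} is a set of edges that meets every vertex.

\begin{Thm}\label{T:tree}
Give the edges of $K_{m,n}$ independent exponential costs of mean $1$. The number of edges in the cheapest edge cover has the same distribution as the smallest size of an edge cover of a uniform spanning tree of $K_{m,n}$, or equivalently, as the independence number of that tree.
\end{Thm}

Both results are special cases. Theorem~\ref{T:matroid} allows weighted vertices, incomplete matchings and matroid constraints, and Theorem~\ref{T:cover} describes the whole minimum edge cover on an arbitrary bipartite graph. The two proofs follow one plan. We define a certificate of optimality so rigid that no instance has two of them, and compute the probability density of each certificate. We then recognise the result as the law of a simple random process.

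\section{Background}\label{S:background}

The limit $\zeta(2)$ of $\E(C_n)$ was predicted by Marc M\'ezard and Giorgio Parisi \cite{MP} and proved by David Aldous \cite{Aldous}. Parisi's formula $\E(C_n)=\sum_{i\le n}i^{-2}$ was proved in \cite{LW,NPS}. It was extended to weighted vertices and polymatroids in \cite{W-BCR,HW}, and the higher moments were studied in \cite{W-acta}, where it is shown that
\begin{equation}\label{variance}
n\operatorname{var}(C_n)\to\sigma^2=4\zeta(2)-4\zeta(3).
\end{equation}

Less has been known about distributions. Sven Erick Alm and Gregory Sorkin \cite{AS} treated matchings of at most four edges. Recently W\"astlund \cite{W-mgf} gave a recursion that computes the moment generating function of the total cost, for matchings of any size when all rates are equal. Gilles Mordant \cite{Mordant} then proved the long conjectured central limit theorem, working with uniform costs. He starts from an exact density for a dual solution, and approximates it in total variation by a simpler law. What Theorem~\ref{T:dice} adds is an exact construction from independent random variables, for all the edge costs jointly.

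To see what this gives, let the throws occur at the times of a Poisson process of rate $n$, so that the gaps between them can serve as the numbers $E_t/n$. Let $A_i$ and $B_i$ be the first and second times that face $i$ comes up. The pairs $(A_i,B_i)$ are independent, and their common law $\nu$ has density $e^{-b}$ on $\{0\le a\le b\}$. Put
\[ N(s)=\#\{i:A_i\le s\},\qquad S(s)=\#\{i:A_i\le s<B_i\}. \]
Then Theorem~\ref{T:dice} says that, in distribution,
\begin{equation}\label{continuous}
\text{row $i$ pays }\int_{A_i}^{B_i}\frac{ds}{N(s)},\qquad\text{and}\qquad C_n=\int_0^\infty\frac{S(s)}{N(s)}\,ds,
\end{equation}
where $0/0=0$. Given $N(s)$, the variable $S(s)$ is binomial with success probability $\theta(s)=s/(e^s-1)$. Parisi's formula follows at once:
\[ \E(C_n)=\int_0^\infty\frac{s\,(1-e^{-ns})}{e^s-1}\,ds=1+\frac14+\dots+\frac1{n^2}. \]

We state three further consequences, which to our knowledge are new. They are proved in Section~\ref{S:asymptotics}. The first concerns the most expensive edge. For uniform costs, Alan Frieze and Sorkin \cite{FS} showed that its cost is of order $(\log n)/n$.

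\begin{Cor}\label{C:gumbel}
Let $M_n$ be the largest cost of an edge in the minimum perfect matching. For every real $z$,
\[ \Pr\left(nM_n\le\log n+\log\log n+z\right)\to\exp(-e^{-z}). \]
\end{Cor}

Large deviations of minimum matching have been studied by the non-rigorous replica and cavity methods \cite{MPS}. For a probability measure $\mu$ on $\{0\le a\le b\}$, let $H(\mu)$ be its relative entropy with respect to $\nu$, and let
\[ \Psi(\mu)=\int_0^\infty\psi_\mu(s)\,ds,\qquad \psi_\mu(s)=\frac{\mu(a\le s<b)}{\mu(a\le s)}. \]

\begin{Cor}\label{C:ldp}
For every $c>0$,
\begin{align*}
\frac1n\log\Pr(C_n\le c)&\to-\inf\{H(\mu):\Psi(\mu)\le c\},\\
\frac1n\log\Pr(C_n\ge c)&\to-\inf\{H(\mu):\Psi(\mu)\ge c\}.
\end{align*}
Both limits are finite. The first is negative if $c<\zeta(2)$, and the second if $c>\zeta(2)$.
\end{Cor}

\begin{Cor}\label{C:clt}
The $L^1$ Wasserstein distance between the law of $\sqrt n\,(C_n-\zeta(2))$ and $\mathcal N(0,\sigma^2)$ is of order exactly $n^{-1/2}$.
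\end{Cor}

\section{Collecting coupons in a matroid}\label{S:matroid}

Let $M$ and $M'$ be matroids without loops on a finite set $V$ of rows and a finite set $W$ of columns, both of rank at least $k\ge1$. A \emph{$k$-matching} is a set of $k$ disjoint edges whose rows are independent in $M$ and whose columns are independent in $M'$. Truncating $M$ to rank $k$ does not change the $k$-matchings, and from now on we assume that $M$ has rank exactly $k$. Repeated copies of a row are regarded as parallel elements, so two copies of the same row form a circuit.

The rows and columns have positive weights $r_v$ and $c_w$, and we write $r(\cdot)$ and $c(\cdot)$ for the total weight of a set. The costs $X_{vw}$ are independent and exponential of rate $r_vc_w$. Almost surely the minimum $k$-matching is unique. We say that a row \emph{pays} the cost of its edge in this matching, and pays 0 if it is unused.

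The die is replaced by two independent collector processes, which are the urn processes of \cite{BCR,HW}.

On the column side we draw columns independently, with probabilities proportional to their weights. The span of the columns drawn passes through flats $\emptyset=F_0\subset F_1\subset\cdots$, where $F_i$ has rank $i$. Let
\[ \Gamma_j=c(W\setminus F_{k-j}),\qquad 0\le j\le k. \]

On the row side, copies of each row $v$ arrive according to independent Poisson processes of rate $r_v$. Let $\rho(s)$ be the rank of the arrivals up to time $s$. One of these arrivals is \emph{essential} at time $s$ if deleting it would lower that rank. Let
\begin{equation}\label{charge}
Y_v=\int_{\{s\,:\text{ an arrival of $v$ is essential at time $s$}\}}\frac{ds}{\Gamma_{\rho(s)}}.
\end{equation}

\begin{Thm}\label{T:matroid}
The amounts paid by the rows, together with the span of the columns in the minimum $k$-matching, have the same joint distribution as $(Y_v)_{v\in V}$ and $F_k$.
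\end{Thm}

Suppose that all sets are independent, all weights are 1, and $|V|=|W|=k=n$. Then $\Gamma_j=j$, $\rho(s)=N(s)$, and an arrival is essential as long as it is the only copy of its row. So \eqref{charge} becomes \eqref{continuous}, and Theorem~\ref{T:dice} follows.

\section{Certificates, and the proof of Theorem~\ref{T:matroid}}\label{S:proof}

We may assume that $M'$ has rank exactly $k+1$. If the rank is larger, truncation to $k+1$ changes nothing in the statement. If it is $k$, then $F_k=W$ and only the payments are in question. In that case we add a column of weight $\varepsilon$ as a coloop and let $\varepsilon\to0$. With probability tending to 1, the minimum $k$-matching is unchanged. Also with probability tending to 1, the new column is drawn only after the old ones have been spanned, and then its only effect on \eqref{charge} is to add $\varepsilon$ to the positive numbers $\Gamma_1,\dots,\Gamma_k$.

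\subsection{Reading off the optimum from a certificate}

A \emph{certificate} consists of the following.
\begin{enumerate}
\item[(a)] A maximal chain of flats $\emptyset=F_0\subset\dots\subset F_{k+1}=W$ in $M'$, and numbers $0=x_0<x_1<\dots<x_k$. The \emph{column classes} are $W_j=F_{k+1-j}\setminus F_{k-j}$ for $0\le j\le k$. We put $x(w)=x_j$ for $w\in W_j$.
\item[(b)] A strictly increasing chain of flats $\emptyset=D_0\subset\dots\subset D_\ell=V$ in $M$, and numbers $u_1<\dots<u_\ell$ different from the $x_j$. The \emph{row classes} are $V_i=D_i\setminus D_{i-1}$. We put $u(v)=u_i$ for $v\in V_i$.
\item[(c)] A set $Z$ of edges that becomes a spanning tree when every class is contracted to a point. For each $i$, the ends in $V_i$ of the edges of $Z$, taken with multiplicity, must form a circuit of $M/D_{i-1}$ whose span in that matroid is $V_i$.
\end{enumerate}
It is a certificate \emph{for} the cost matrix $X$ if
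\begin{equation}\label{dual}
X_{vw}\ge u(v)-x(w)\quad\text{for all $v,w$, with equality exactly on $Z$.}
\end{equation}
This is a particular dual solution of the weighted matroid intersection problem \cite{Frank}, but we need nothing from that theory.

\begin{Prop}\label{P:unique}
A cost matrix has at most one certificate. If it has one and the tree is rooted at $W_0$, then the edges joining $W_1,\dots,W_k$ to their parents form a minimum $k$-matching, and its columns span $F_k$.
\end{Prop}

\begin{proof}
For a column $y$, let $K(y)$ be the minimum cost of a $k$-matching whose columns together with $y$ form a basis of $M'$. Let $d_i=\rk D_i-\rk D_{i-1}$. A basis of $M$ has at most $\rk D_i$ elements in $D_i$, so the sum of $u$ over it is at least $\sum_i d_iu_i$. A basis of $M'$ has at most $i$ elements in $F_i$, so the sum of $x$ over it is at most $\sum_j x_j$. By \eqref{dual},
\begin{equation}\label{K}
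K(y)\ge\sum_id_iu_i-\sum_jx_j+x(y).
\end{equation}

Now root the tree at the class of $y$, and take the edges that join the other $k$ column classes to their parents. Their columns together with $y$ contain one element of each column class, and therefore form a basis. We have taken all edges of $Z$ except one at each row class. A circuit minus one element is a basis of its span, so the rows of the chosen edges form a basis of $M$. These edges are thus a $k$-matching that attains equality in \eqref{K}.

The columns of every $k$-matching extend to a basis of $M'$. Hence the minimum cost is $\min K$, which is attained for $y\in W_0$. The corresponding matching has $k$ independent columns in $F_k$, and this proves the second statement.

Moreover $x(y)=K(y)-\min K$, so $X$ determines the data in (a). Put $\tilde u(v)=\min_w(X_{vw}+x(w))$. Then $\tilde u\ge u$, with equality at all ends of edges of $Z$. By (c), the flat $\{v:u(v)\le t\}$ is therefore the span of $\{v:\tilde u(v)\le t\}$ for every $t$. So $X$ also determines the data in (b), and then \eqref{dual} determines $Z$.
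\end{proof}

We have not shown that a certificate exists. That will follow when we find that the probabilities add up to 1.

\subsection{The probability of a certificate}

Fix the two chains and the set $Z$. Since $Z$ is a tree on the classes, the linear map from $(x_1,\dots,x_k,u_1,\dots,u_\ell)$ to $(u(v)-x(w))_{vw\in Z}$ has determinant $\pm1$. We integrate out the costs of the other edges, as in \cite{DFM,Mordant}. The event that $X$ has a certificate with these chains and this $Z$ then has, in the variables $x_j$ and $u_i$, the density
\begin{equation}\label{density}
\prod_{vw\in Z}\Big(r_vc_w\one\{x(w)<u(v)\}\Big)\cdot\exp\Big(-\sum_{v,w}r_vc_w\,(u(v)-x(w))^+\Big).
\end{equation}
Let
\[ R(t)=r(\{v:u(v)\ge t\}),\qquad\Gamma(t)=c(\{w:x(w)<t\}),\qquad\gamma_j=c(W_j). \]
The sum in the exponent is $\int_0^\infty R(t)\Gamma(t)\,dt$. With $\Gamma_j=c(W\setminus F_{k-j})=\gamma_0+\dots+\gamma_j$ as before and $x_{k+1}=\infty$, we have $\Gamma(t)=\Gamma_j$ for $x_j<t\le x_{j+1}$.

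Root the tree at $W_0$. Let $v_j$ be the row on the edge from $W_j$ to its parent ($1\le j\le k$), and let $z_i$ be the row on the edge from $V_i$ to its parent ($1\le i\le\ell$). Whenever \eqref{density} is nonzero,
\begin{enumerate}
\item[(R1)] $x_j<u(v_j)$ for every $j$, and
\item[(R2)] for every $i$, the row $z_i$ and those $v_j$ that lie in $V_i$ form a circuit of $M/D_{i-1}$ with span $V_i$.
\end{enumerate}
By a \emph{record} we mean the data in (a) and (b) together with rows $v_j$ and $z_i$ satisfying (R1) and (R2). A record forgets the column ends of the edges of $Z$. It still tells us that $v_j$ pays $u(v_j)-x_j$ and that the remaining rows pay nothing.

\begin{Prop}\label{P:sum}
The sum of \eqref{density} over all certificates with a given record is
\begin{equation}\label{record}
\prod_{j=0}^k\frac{\gamma_j}{\Gamma_j}\;\times\;\prod_{j=1}^kr_{v_j}\Gamma(x_j)\cdot\prod_{i=1}^\ell r_{z_i}\Gamma(u_i)\cdot\exp\Big(-\int_0^\infty R(t)\Gamma(t)\,dt\Big).
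\end{equation}
\end{Prop}

\begin{proof}
The edge from $W_j$ to its parent can use any column of $W_j$, and these choices give the factor $\gamma_1\cdots\gamma_k$. The edge from $V_i$ to its parent can use any column $w$ with $x(w)<u_i$, with weight $c_w$, subject to the condition that following parents always leads to $W_0$.

The children of $V_i$ are the classes $W_j$ with $v_j\in V_i$. Let $g_i$ be their total weight. There is at least one child, so $u_i>0$ by (R1), and all of $W_0$ is available to $V_i$. Let $a_{ii'}$ be the total weight of the columns $w$ that lie in a child of $V_{i'}$ and satisfy $x(w)<u_i$. By the directed matrix-tree theorem, the choices of parents for the row classes have total weight $\det\Lambda$, where
\[ \Lambda_{ii'}=\Gamma(u_i)\one\{i=i'\}-a_{ii'},\qquad 1\le i,i'\le\ell. \]

If $i'\le i$, then $a_{ii'}=g_{i'}$ by (R1). Writing $\one$ for the all-ones vector, we see that $U=\Lambda+\one g^T$ is upper triangular with diagonal entries $\Gamma(u_i)$. Moreover $\Lambda\one=\gamma_0\one$ and $g^T\one=\Gamma_k-\gamma_0$, so $U\one=\Gamma_k\one$. Therefore
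\[ \det\Lambda=\det U\cdot\left(1-g^TU^{-1}\one\right)=\frac{\gamma_0}{\Gamma_k}\prod_{i=1}^\ell\Gamma(u_i). \]
Finally $\Gamma(x_j)=\Gamma_{j-1}$, which gives
\[ \frac{\gamma_0\gamma_1\cdots\gamma_k}{\Gamma_k}=\prod_{j=0}^k\frac{\gamma_j}{\Gamma_j}\cdot\prod_{j=1}^k\Gamma(x_j).\qedhere \]
\end{proof}

Spanning tree sums are known to factor when the neighbourhoods are nested \cite{EvW}, and Mordant \cite{Mordant} uses such a triangular determinant for the assignment problem. The next step, which interprets \eqref{record} exactly, is the one that produces the dice game.

\subsection{Recognising the collector processes}

The factor to the left of $\times$ in \eqref{record} is the probability that the column process produces the chain $F_0\subset\dots\subset F_{k+1}$. We fix this chain and identify the factor to the right.

Consider a Markov process whose state is a flat $D$ of $M$ and a set $L$ of rows that is independent in $M/D$. Both are empty at time 0. With $j=\rk D+|L|$, each row $v\notin D$ arrives at rate $r_v\Gamma_j$, and one of two things happens.
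\begin{itemize}
\item If $L+v$ is independent in $M/D$, then $v$ joins $L$. We call this an \emph{opening}.
\item Otherwise $L+v$ contains a unique circuit of $M/D$. We replace $D$ by the span of $D$ and this circuit, and remove the members of the circuit from $L$. We call this a \emph{closing}.
\end{itemize}
The rows that leave $L$ in a closing form a basis of the new $D$ over the old one. So the rest of $L$ is independent over the new $D$, and $j$ is unchanged. An opening increases $j$ by 1. Since all $\Gamma_j$ are positive, the process almost surely stops at $D=V$, after exactly $k$ openings and at most $k$ closings.

The trajectories of this process are precisely the records with the given column chain. Indeed, let the $j$th opening be an arrival of $v_j$ at time $x_j$, and let the $i$th closing be an arrival of $z_i$ at time $u_i$ that produces the flat $D_i$. The rows leaving $L$ at time $u_i$ lie in $V_i$, and every $v_j$ leaves at some time, so (R1) and (R2) hold.

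Conversely, take a record and feed its arrivals to the process. By (R2), those $v_j$ that are outside $D_{i-1}$ are independent in $M/D_{i-1}$. It follows by induction over the arrivals that the state at time $t$ is
\[ D=\{v:u(v)\le t\},\qquad L=\{v_j:x_j\le t<u(v_j)\}. \]
For by (R1), $v_j$ is outside $D$ when it arrives, so it causes an opening. And when $z_i$ arrives, the other members of its circuit in (R2) are all in $L$, so it causes the closing that produces $D_i$.

Along this trajectory the total jump rate at time $t$ is $R(t)\Gamma(t)$, and the jumps that occur have rates $r_{v_j}\Gamma(x_j)$ and $r_{z_i}\Gamma(u_i)$. The factor to the right of $\times$ in \eqref{record} is thus the probability density of the trajectory.

\begin{proof}[Proof of Theorem~\ref{T:matroid}]
We have just seen that \eqref{record} has total mass 1. By Propositions~\ref{P:unique} and~\ref{P:sum}, the matrix $X$ almost surely has exactly one certificate, and its record is distributed as a chain from the column process followed by a trajectory of the Markov process. Each row pays the length of time that it spends in $L$.

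Change to the time $s=\int_0^t\Gamma(t')\,dt'$. Each row $v\notin D$ now arrives at rate $r_v$, whatever the column chain is. We can therefore drive the process by the independent Poisson arrivals of Section~\ref{S:matroid}, ignoring those that fall in $D$.

By induction, the arrivals not currently in $L$ lie in $D$ and span it. None of them is essential, because an ignored arrival is spanned by earlier ones, and each member of a closed circuit is spanned by the other members and the old $D$. Since $L$ is independent in $M/D$, we get $\rho(s)=\rk D+|L|$, and the essential arrivals are exactly those in $L$. Hence $dt=ds/\Gamma_{\rho(s)}$, and the time that $v$ spends in $L$, measured by $t$, is $Y_v$.
\end{proof}

\section{The stronger conjecture of Buck, Chan and Robbins}\label{S:BCR}

In this section we consider ordinary matchings, with arbitrary weights and $k\le\min(|V|,|W|)$. Let $C^{(k)}$ be the cost of the minimum $k$-matching, and let $I_j$ and $J_j$ be the sets of rows and columns in the minimum $j$-matching. In the collector processes, let $I'_j$ and $J'_j$ be the sets of the first $j$ different rows and columns, and put
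\[ \Sigma=\sum_{\substack{a,b\ge0\\a+b<k}}\frac1{r(V\setminus I'_a)\,c(W\setminus J'_b)}. \]
Marshall Buck, Clara Chan and David Robbins \cite{BCR} conjectured that $\E(C^{(k)})=\E(\Sigma)$, which was proved in \cite{W-BCR}. They also proposed the following stronger identity (Conjecture~3 in the arXiv version of \cite{BCR}), of which we know no earlier proof.

\begin{Thm}\label{T:BCR}
If $I\subset V$ and $J\subset W$ have $k-1$ elements each, then
\[ \E\left(C^{(k)};\,I_{k-1}=I,\,J_{k-1}=J\right)=\E\left(\Sigma;\,I'_{k-1}=I,\,J'_{k-1}=J\right). \]
\end{Thm}

\begin{proof}
For sets $I,J$ of a common size $j\in\{k-1,k\}$, let
\[ \Delta(I,J)=\E\left(C^{(k)};\,I_j=I,\,J_j=J\right)-\E\left(\Sigma;\,I'_j=I,\,J'_j=J\right). \]

We first show that $\Delta$ vanishes on sets of size $k$. An arrival is essential if it is the only copy of its row and at most $k$ different rows have been seen. Let $\Theta_j$ be the integral of the number of rows seen exactly once, over the period when exactly $j$ different rows have been seen. By Theorem~\ref{T:matroid}, $(C^{(k)},I_k,J_k)$ is distributed as
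\[ \Big(\sum_{j=1}^k\frac{\Theta_j}{c(W\setminus J'_{k-j})},\ I'_k,\ J'_k\Big). \]
Let $T_j$ be the time when the $j$th different row arrives, and let $U$ be a set of $j$ rows. On the event that $U$ is the set of rows seen by time $s$, the expected number of rows seen exactly once is
\[ s\cdot\sum_{v\in U}r_ve^{-r_vs}\,e^{-r(V\setminus U)s}\prod_{v'\in U-v}(1-e^{-r_{v'}s}). \]
This is $s$ times the density of $T_j$ on the event $I'_j=U$. In both situations the conditional law of $I'_k$ is the same, and depends only on $U$. Integrating over $s$ and summing over $U$, we get
\[ \E(\Theta_j;\,I'_k=I)=\E(T_j;\,I'_k=I)=\E\Big(\sum_{a<j}\frac1{r(V\setminus I'_a)};\,I'_k=I\Big). \]
Since the two collector processes are independent, $\Delta(I,J)=0$ when $|I|=|J|=k$.

Now let $|I|=|J|=k-1$. Merge the rows outside $I$ into one row and the columns outside $J$ into one column, keeping the smallest cost in each merged cell. We use two facts from \cite[Sections 2.2--2.4]{BCR}. The event $\{I_{k-1}=I,\,J_{k-1}=J\}$ holds for $X$ if and only if it holds for the merged $k\times k$ matrix. And on this event, the minimum $k$-matching of $X$ is obtained from that of the merged matrix by returning the entries to their original positions.

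The position of the minimum of independent exponentials is independent of its value. So given the merged matrix, on this event, the new row $v$ and the new column $w$ have probability $r_vc_w/(r(V\setminus I)\,c(W\setminus J))$. The collector processes take their $k$th step by the same rule, and $\Sigma$ is determined before that step. Put
\[ G(I,J)=\frac{\Delta(I,J)}{r(V\setminus I)\,c(W\setminus J)\prod_{v\in I}r_v\prod_{w\in J}c_w}. \]
The first part of the proof now says that for all sets $I^+,J^+$ of size $k$,
\[ \sum_{v\in I^+}\sum_{w\in J^+}G(I^+-v,\,J^+-w)=0. \]

By Gottlieb's theorem \cite{Gottlieb}, a function on the $(k-1)$-subsets of a set with at least $2k-1$ elements is determined by its sums over the subsets of each $k$-set. Applying this in each variable gives $G=0$ when $|V|,|W|\ge2k-1$. Finally, the merging shows that $\Delta(I,J)$ depends on the weights outside $I$ and $J$ only through their two sums. We can therefore split one such row and one such column into pieces until the size condition holds.
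\end{proof}

\section{Edge covers and the game of Slither}\label{S:cover}

Now take any finite simple bipartite graph without isolated vertices, with rows $V$ and columns $W$. The costs $X_e$ are independent and exponential with arbitrary rates $\lambda_e>0$. Let $d_v$ be the sum of the rates at the vertex $v$.

Let every vertex $v$ independently point to a neighbour $f(v)$, choosing $w$ with probability $\lambda_{vw}/d_v$. Call a set $P$ of vertices a \emph{kernel} if $f(P)$ is the complement of $P$. A kernel is determined by its set $A$ of rows, and $A$ can be any fixed point of the increasing map $A\mapsto V\setminus f(W\setminus f(A))$. So there is a kernel $P^*$ that contains the rows of all other kernels. For a kernel $P$, let $Q(P)$ be the set of rows with exactly one preimage in $P$.

In the game of Slither \cite{W-slither}, two players take turns moving a token, here from $v$ to any $w$ with $f(w)=v$, and a player who cannot move loses. The set $P^*$ consists of the positions won by the previous player, when drawn positions are counted as such if they are rows. The edges $vf(v)$ with $v\in P^*$ are then the winning moves.

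\begin{Thm}\label{T:cover}
The minimum edge cover and its cost have the same joint distribution as
\[ \{vf(v):v\in P^*\}\qquad\text{and}\qquad\sum_{v\in P^*\cup Q(P^*)}\frac{E_v}{d_v}, \]
where the $E_v$ are exponential of mean $1$, independent of each other and of $f$.
\end{Thm}

\subsection{Certificates for edge covers}

\begin{Prop}\label{P:kernel}
A kernel $P$ equals $P^*$ if and only if no cycle of $f$ is contained in $P\cup Q(P)$.
\end{Prop}

\begin{proof}
Suppose there is such a cycle. Its columns are in $P$, so its rows are in $Q(P)$, and the only preimage in $P$ of each of them is its predecessor on the cycle. Replacing the columns of the cycle by its rows gives a kernel with more rows. Hence $P\ne P^*$.

Suppose conversely that $P\ne P^*$. Then $P^*\setminus P$ is a nonempty set of rows, and $P\setminus P^*$ is a set of columns. Each vertex of $P^*\setminus P$ has a preimage in $P$, and all such preimages are in $P\setminus P^*$. The same holds with $P$ and $P^*$ interchanged. The two differences therefore have equal size, and $f$ maps each of them bijectively onto the other. So $P^*\setminus P\subset Q(P)$, and the union of the two differences contains a cycle.
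\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:cover}]
This time a certificate is a triple $(P,g,y)$. Here $P$ is a set of vertices, and $g$ assigns a neighbour to each vertex of $P$ in such a way that $g(P)$ is the complement of $P$. Also, $g$ assigns a neighbour to each vertex in the set $Q$ of rows with exactly one preimage in $P$. We require that $g$ has no cycles, including cycles of length 2. The function $y$ is positive on $P\cup Q$ and zero elsewhere. The triple is a certificate for $X$ if $X_{vw}\ge y_v+y_w$ on all edges, with equality exactly on the edges $vg(v)$, $v\in P\cup Q$.

In that case every edge cover costs at least $\sum_vy_v$. The cover $\mathcal S=\{vg(v):v\in P\}$ meets each vertex of $P\cup Q$ exactly once, so it costs exactly $\sum_vy_v$ and is minimum.

Suppose that $(P',g',y')$ is another certificate for $X$. Then $\sum_vy'_v$ is also the cost of $\mathcal S$. This forces $X_{vw}=y'_v+y'_w$ on $\mathcal S$, and $y'_v=0$ whenever $\mathcal S$ meets $v$ more than once. We claim that $y'\le y$ on the rows and $y'\ge y$ on the columns, and use induction on the number of steps of $g$ needed to leave $P\cup Q$. A column outside $P\cup Q$ has $y=0$. A row outside $P\cup Q$ is met at least twice by $\mathcal S$, and has $y'=0$. For a row $v\in P\cup Q$,
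\[ y'_v\le X_{vg(v)}-y'_{g(v)}\le X_{vg(v)}-y_{g(v)}=y_v. \]
For a column $w\in P$, the edge $wg(w)$ is in $\mathcal S$, so
\[ y'_w=X_{wg(w)}-y'_{g(w)}\ge X_{wg(w)}-y_{g(w)}=y_w. \]
This proves the claim, and by symmetry $y'=y$. The edges with $X_{vw}=y_v+y_w$ form a forest in which each tree has exactly one vertex with $y=0$, and $g$ points towards that vertex. So $g'=g$. The columns of $P$ are those with $y>0$, and they determine the rows of $P$. Thus $X$ has at most one certificate.

For fixed $(P,g)$, the map from $(y_v)_{v\in P\cup Q}$ to $(y_v+y_{g(v)})_{v\in P\cup Q}$ has determinant 1, since $g$ has no cycles. The event that $X$ has the certificate $(P,g,y)$ therefore has density
\[ \prod_{v\in P\cup Q}\lambda_{vg(v)}\cdot\exp\Big(-\sum_{vw}\lambda_{vw}(y_v+y_w)\Big)
=\prod_{v\in P\cup Q}\frac{\lambda_{vg(v)}}{d_v}\cdot\prod_{v\in P\cup Q}d_ve^{-d_vy_v} \]
in $y$. On the right, the first product is the probability that $f$ extends $g$, and the second is the density of $(E_v/d_v)_{v\in P\cup Q}$. By Proposition~\ref{P:kernel}, each $f$ extends $g$ for exactly one pair $(P,g)$, and that pair has $P=P^*$. So the total mass is 1, and the theorem follows.
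\end{proof}

\subsection{From the random mapping to a spanning tree}

We prove Theorem~\ref{T:tree} more generally for rates $r_vc_w$ on $K_{m,n}$, with the spanning tree chosen with probability proportional to the product of the rates of its edges. We write $\alpha$ for the independence number. By K\"onig's theorem, it equals the smallest size of an edge cover in every bipartite graph without isolated vertices.

\begin{proof}[Proof of Theorem~\ref{T:tree}]
In the graph $G_f$ formed by all the edges $vf(v)$, the set $P^*$ is independent, and the winning moves form an edge cover of size $|P^*|$. So $|P^*|=\alpha(G_f)$, and by Theorem~\ref{T:cover} it remains to compare $G_f$ with a spanning tree. We use Andr\'e Joyal's bijection \cite{Joyal}, turning cycles into a path by Foata's transformation in a suitable order.

Delete the edges of the cycles of $f$. This leaves a forest of trees $T_x$ rooted at the cyclic vertices $x$. Call a root $x$ \emph{free} if $\alpha(T_x)>\alpha(T_x-x)$. However we add edges between the roots, the independence number of the result is $\sum_x\alpha(T_x-x)$ plus the independence number of the graph induced on the free roots.

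Order the cyclic rows with the free ones first, and otherwise by their labels. Write each cycle starting from its largest row, its \emph{leader}, and concatenate the cycles in increasing order of leaders. We obtain a path through all the roots, from a row to a column. Together with the forest, it gives a spanning tree $T$ with one marked row and one marked column. This is a bijection. The path between the marks determines the forest and thus the order, and we recover the cycles by cutting the path before each row that is larger than all earlier rows.

The in-degree of a vertex under $f$ is its degree in $T$ if it is marked, and one less otherwise. The probability of $f$ is proportional to the product of the vertex weights raised to their in-degrees. Summing over the marks shows that $T$ has the required distribution.

Finally we check that $\alpha(T)=\alpha(G_f)$. A cycle whose leader is not free is followed in the path by another such leader or by nothing. Its free roots therefore induce the same graph in $T$ as in $G_f$, and are not adjacent to any other free roots. In the remaining cycles all rows are free. These cycles make up an initial segment of the path, with say $q$ rows and $q$ columns. In both graphs, these $2q$ vertices have a perfect matching and the $q$ rows are independent. So in both graphs the free roots among them have independence number $q$.
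\end{proof}

\subsection{Reading off the number of edges from two dice}

There is also a coupon collector description. Take a row die and a column die, with probabilities proportional to the weights. Let $a(q)$ be the number of different rows in the first $q$ throws of the row die, and let $b(p)$ be the number of different columns in the first $p$ throws of the column die.

\begin{Prop}\label{P:twodice}
Let $q$ be the least nonnegative integer with $q+b(m-a(q))\ge n$. On $K_{m,n}$ with rates $r_vc_w$, the number of edges in the minimum edge cover is distributed as $q+m-a(q)$.
\end{Prop}

\begin{proof}
Put $V^0=V$, $W^t=W\setminus f(V^t)$ and $V^{t+1}=V\setminus f(W^t)$. The sets $V^t$ decrease to the rows of $P^*$, and the sets $W^t$ increase to its columns. List the rows so that every $V^t$ is an initial segment, and the columns so that every $W^t$ is, breaking ties by labels. Encode $f$ by its values along the two lists.

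The set $f(V^t)$ can be read from the code as soon as we know $|V^t|$, and likewise for $f(W^t)$. So the code determines $W^0,V^1,W^1,\dots$, hence the lists, and hence $f$. By counting, the encoding is a bijection onto $W^m\times V^n$. It only reorders the values of $f$, so the code consists of independent throws of the two dice. For these throws, $|W^t|=n-b(|V^t|)$ and $|V^{t+1}|=m-a(|W^t|)$. Thus $|P^*\cap W|$ is the least fixed point of the increasing map $j\mapsto n-b(m-a(j))$, which is $q$, and $|P^*\cap V|=m-a(q)$.
\end{proof}

An ``outer corner conjecture'' of this type is mentioned in \cite{W-slither}. It is not stated there, so we do not claim that Proposition~\ref{P:twodice} is its literal form.

\section{Asymptotics for the assignment problem}\label{S:asymptotics}

Throughout this section the costs are defined by \eqref{continuous}.

\subsection{The most expensive edge}

\begin{proof}[Proof of Corollary~\ref{C:gumbel}]
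Relabel so that $A_1<\dots<A_n$. For $s\ge A_1$ let
\[ \xi(s)=n\int_{A_{\lceil n/2\rceil}}^s\frac{ds'}{N(s')},\qquad\tau_j=\xi(A_j),\qquad\varepsilon_j=\tau_j-\log\frac j{n+1-j}. \]
The gaps $\tau_{j+1}-\tau_j$ are independent and exponential of mean $1/j+1/(n-j)$. So the mean and the variance of $\varepsilon_j$ are both $O(1/\min(j,n+1-j))$. By Kolmogorov's maximal inequality, the maximum of $|\varepsilon_j|$ over $\omega\le j\le n+1-\omega$ is $O_p(\omega^{-1/2})$. Using this with $\omega=1$ and $\omega=\log n$, we get
\begin{equation}\label{tau}
e^{-\tau_1}=O_p(n),\qquad\sum_je^{-\tau_j}=(1+o_p(1))\,n\log n,\qquad\frac1n\sum_j|\varepsilon_j|=o_p(1).
\end{equation}

The inverse of $\xi$ is $A_1+G$, where $G(t)=\frac1n\sum_j(t-\tau_j)^+$. By the last estimate in \eqref{tau}, the function $y\mapsto\tau_{\lceil ny\rceil}$ converges in probability to $\log\frac y{1-y}$ in $L^1(0,1)$. Hence, uniformly in $t$,
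\[ G(t)=\int_0^1\Big(t-\log\frac y{1-y}\Big)^+dy+o_p(1)=\log(1+e^t)+o_p(1). \]

Let $h=\log n+\log\log n+z$. Given $A_1,\dots,A_n$, the differences $B_j-A_j$ are independent and exponential of mean 1. So the events that row $j$ pays more than $h/n$ are conditionally independent, with probabilities
\[ e^{G(\tau_j)-G(\tau_j+h)}=(1+o_p(1))\,\frac{1+e^{\tau_j}}{1+e^{\tau_j+h}}=(1+o_p(1))\,e^{-h}(1+e^{-\tau_j}). \]
The errors are uniform in $j$, because $e^{-\tau_1-h}=O_p(1/\log n)$. By \eqref{tau}, the largest of these probabilities tends to 0 and their sum tends to $e^{-z}$, in probability. The conditional probability that none of the events occurs therefore tends to $\exp(-e^{-z})$, and we take expectations.
\end{proof}

\subsection{Large deviations}

\begin{proof}[Proof of Corollary~\ref{C:ldp}]
We have $C_n=\Psi(\mu_n)$, where $\mu_n$ is the empirical measure of the pairs $(A_i,B_i)$. We use Sanov's theorem in the weak topology \cite[Section 6.2]{DZ}. Some care is needed, because $\Psi$ is not continuous. It is lower semicontinuous by Fatou's lemma, so $\{\Psi\le c\}$ is closed. This gives the upper bound for $\Pr(C_n\le c)$.

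For the lower bounds, let $H(\mu)<\infty$. Then $m(\mu)=\int b\,d\mu$ is finite, and so is $\Psi(\mu)$. If the pairs are sampled from $\mu$ instead of $\nu$, then $\psi_{\mu_n}(s)\to\psi_\mu(s)$ almost surely for each $s$, and $\E\psi_{\mu_n}(s)\le\psi_\mu(s)$. By dominated convergence, $\Psi(\mu_n)\to\Psi(\mu)$ in mean. The usual change of measure gives
\[ \liminf\frac1n\log\Pr\left(|C_n-\Psi(\mu)|<\delta\right)\ge-H(\mu)\qquad\text{for all }\delta>0. \]
Dilating $\mu$ by a factor $\lambda$ multiplies $\Psi$ by $\lambda$ and adds $(\lambda-1)m(\mu)-2\log\lambda$ to $H$. So the two infima are finite, and are unchanged if their constraints are made strict. Both lower bounds follow.

It remains to bound $\Pr(C_n\ge c)$ from above. Let $J=\inf\{H(\mu):\Psi(\mu)\ge c\}$. The pairs $(\mu_n,m(\mu_n))$ are exponentially tight, so a local bound suffices. Consider a limit $(\mu,\bar m)$ of pairs $(\mu^i,m(\mu^i))$ with $\Psi(\mu^i)\ge c$, where $\bar m<\infty$, and put $d=\bar m-m(\mu)\ge0$.

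For $0<\eta<1$, let $\nu_\eta$ have density $\eta^2e^{-\eta b}$. The likelihood ratio of a sample from $\nu$ to a sample from $\nu_\eta$ is $\eta^{-2n}e^{-(1-\eta)n\,m(\mu_n)}$. The relative entropy of $\mu$ with respect to $\nu_\eta$ is $H(\mu)-2\log\eta-(1-\eta)m(\mu)$. So by Sanov's theorem for $\nu_\eta$, the probabilities of shrinking neighbourhoods of $(\mu,\bar m)$ decay at a limiting exponential rate of at least $H(\mu)+(1-\eta)d$. Letting $\eta\to0$, we see that it is enough to prove
\begin{equation}\label{goal}
H(\mu)+d\ge J.
\end{equation}

We may assume that $H(\mu)<\infty$. Let $a_0$ be the essential infimum of $a$ under $\mu$, and let $K>a_0$. We have $\psi_{\mu^i}\le1$ everywhere, and $\psi_{\mu^i}\to\psi_\mu$ on $(a_0,K]$. Moreover,
\[ \int_K^\infty\psi_{\mu^i}(s)\,ds\le\frac{\int(b-K)^+\,d\mu^i}{\mu^i(a\le K)}\to\frac{d+\int(b-K)^+\,d\mu}{\mu(a\le K)}. \]
Letting $K\to\infty$ gives
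\begin{equation}\label{defect}
\limsup\Psi(\mu^i)\le\Psi(\mu)+a_0+d.
\end{equation}

Translate $\mu$ by $(-a_0,-a_0)$. This preserves $\Psi$ and lowers $H$ by $a_0$. Next take $\delta>a_0+d$, and mix in, with weight $\varepsilon$, the translate of $\nu$ by $(0,\delta/\varepsilon)$. That translate has relative entropy $\delta/\varepsilon$, so by convexity the mixture has relative entropy at most $H(\mu)-a_0+\delta$. For every $K$, the new mass contributes at least $\delta-\varepsilon K$ to the integral of $\psi$ over $[K,\infty)$. Applying Fatou's lemma on $[0,K]$ and then letting $K\to\infty$, we find that the lower limit of $\Psi$ of the mixture, as $\varepsilon\to0$, is at least $\Psi(\mu)+\delta$. This exceeds $c$ by \eqref{defect}. Hence $J\le H(\mu)-a_0+\delta$, and \eqref{goal} follows.

Finally, if $H(\mu^i)\to0$, then $\mu^i\to\nu$ and $m(\mu^i)\to m(\nu)$, since $b$ has an exponential moment under $\nu$. Lower semicontinuity and \eqref{defect} then give $\Psi(\mu^i)\to\Psi(\nu)=\zeta(2)$. This proves the statement about signs.
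\end{proof}

\subsection{The central limit theorem}

\begin{proof}[Proof of Corollary~\ref{C:clt}]
Write $p=1-e^{-s}$ and suppress the argument $s$. Then
\begin{equation}\label{linear}
\frac SN-\theta=\frac{S-\theta N}{np}-\Big(\frac N{np}-1\Big)\Big(\frac SN-\theta\Big).
\end{equation}
The left-hand side integrates to $C_n-\zeta(2)$. The first term on the right integrates to $\frac1n\sum_i\varphi(A_i,B_i)$, where
\[ \varphi(a,b)=\int_a^b\frac{ds}p-\int_a^\infty\frac{\theta\,ds}p=\log(e^b-1)-\frac a{1-e^{-a}}. \]
Under $\nu$ this function has mean zero and finite moments of all orders.

The last term of \eqref{linear} has $L^2$ norm at most $(np)^{-1/2}$, and this integrates to $O(1/n)$ over the range $np\le1$. For $np>1$, let $N'$ be binomial with parameters $n+1$ and $p$. Comparing binomial coefficients gives
\[ \E\,\frac{(N-np)^2}{N+1}\le\frac{\E(N'-1-np)^2}{(n+1)p}\le2. \]
Given $N\ge1$, the ratio $S/N$ has mean $\theta$ and variance at most $2\theta(1-\theta)/(N+1)$. Also $\Pr(N=0)=e^{-ns}$. So for $np>1$ the $L^2$ norm of the last term is at most
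\[ e^{-ns/2}+\frac{2\sqrt{\theta(1-\theta)}}{np}. \]
This too integrates to $O(1/n)$, since $1-\theta=O(s)$ near zero and $\theta$ decays exponentially. By Minkowski's inequality,
\[ \Big\|C_n-\zeta(2)-\frac1n\sum_{i=1}^n\varphi(A_i,B_i)\Big\|_2=O(1/n). \]

Comparison with \eqref{variance} shows that $\varphi$ has variance $\sigma^2$. By Esseen's mean central limit theorem \cite{Esseen}, a normalised sum of $n$ independent copies of a variable with finite third moment is within $O(n^{-1/2})$ of its Gaussian limit in $L^1$ Wasserstein distance. This gives the upper bound. The lower bound holds because the mean of $\sqrt n\,(C_n-\zeta(2))$ is asymptotic to $-n^{-1/2}$.
\end{proof}

\section{Further generalisations}

In the polymatroid flow problem of Martin Hessler and W\"astlund \cite{HW}, each pair $v,w$ is joined by a sequence of edges whose costs form a Poisson process of rate $r_vc_w$, and independence is defined for multisets of vertices. This includes problems with vertex capacities. Theorem~\ref{T:matroid} gives the law of the minimum cost here too. Split each vertex into $h$ copies of equal weight, attach each edge to random copies, and call a set of copies independent if the corresponding multiset is. This defines two matroids. As $h\to\infty$, with probability tending to 1, the edges of the optimal flow land on different copies. So do the finitely many draws that matter in \eqref{charge}. Hence the cost is still distributed as $\sum_vY_v$, where $\rho$ is the rank of the multiset of arrivals, and $\Gamma_j$ is the weight of the columns that could raise the rank of the column draws from $k-j$.

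We have not settled the conjecture in \cite{W-mgf} that the moment generating function of the cost has no zeros of smaller modulus than its first pole. Nor do we have a version of Theorem~\ref{T:dice} for the complete graph. Both proofs of uniqueness above use the bipartition, and a different choice of certificate seems to be needed there.

\end{document}
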